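\documentclass[11pt,leqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{hypothesis}[theorem]{\sc Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title[Derived length and fixed-point-free automorphisms]{On the Derived Length of a Finite Group with a Fixed-Point-Free Automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derived length of a finite group with a fixed-point-free automorphism of order six is bounded by an absolute constant. We also prove that if $n$ divides $p-1$, then a finite $p$-group with a fixed-point-free automorphism of order $n$ has derived length at most $2^{n-1}-1$.
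\end{abstract}

\maketitle

\section{Introduction}

An automorphism $\varphi$ of a group $G$ is called fixed-point-free if $C_G(\varphi)=1$. Several classical theorems show how strongly such an automorphism restricts a finite group. If the order $n$ of $\varphi$ is a prime, then $G$ is nilpotent by Thompson's theorem \cite{thompson}, and its class is bounded in terms of $n$ by Higman's theorem \cite{higman}. For arbitrary $n$ the group $G$ is soluble \cite{rowley}, and Dade proved that its Fitting height is bounded in terms of $n$ \cite{dade}. For Lie rings even more is true. Kreknin showed in 1963 that a Lie ring with a fixed-point-free automorphism of order $n$ is soluble, with derived length bounded in terms of $n$ \cite{kreknin}.

It is a long-standing problem whether Kreknin's theorem holds for finite groups.
\medskip

{Problem.} {\it Is the derived length of a finite group with a fixed-point-free automorphism of order $n$ bounded in terms of $n$ only?}
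\medskip

The theorems quoted above reduce the problem to $p$-groups. The difficulty there is that the derived length of the associated Lie ring can be smaller than that of the group. A positive answer is known when $n$ is a prime, and when $n=4$ by the work of Gorenstein and Herstein \cite{gorher} and Kov\'acs \cite{kovacs}. Shalev obtained a bound that depends also on the rank of the group \cite{shalev}. As far as we know, no other composite order has been settled. We refer to \cite{khbook,khsurvey} for background. In this paper we settle the smallest open order.
\medskip

{Theorem A.} {\it Let $G$ be a finite group with a fixed-point-free automorphism of order dividing $6$. Then the derived length of $G$ is at most $264$. If $G$ is nilpotent, its derived length is at most $12$.}
\medskip

For arbitrary $n$ we solve the problem for all primes in one residue class modulo $n$.
\medskip

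{Theorem B.} {\it Let $G$ be a finite $p$-group with a fixed-point-free automorphism $\varphi$ whose order $n$ divides $p-1$. Then the derived length of $G$ is at most $2^{n-1}-1$. More precisely, it is at most $2^d-1$, where $d$ is the number of distinct eigenvalues of $\varphi$ on the $\varphi$-composition factors of $G$.}
\medskip

We do not solve the problem in full. It remains open for $p$-groups in which $n\geq 8$ is composite and $p\not\equiv1\pmod n$.

The proofs bear a loose resemblance to that of Shumyatsky's theorem that, for a multilinear commutator $w$, the exponent of $w(G)$ is controlled by the nilpotent subgroups generated by $w$-values \cite{shum}. There a coprime action is used to show that each layer of a tower is generated by long commutators with entries in a prescribed generating set. This moves the question into subgroups generated by elements of the prescribed kind. We work with eigenvectors of $\varphi$ rather than word values, and no result of \cite{shum} is needed. To each set $\Sigma$ of eigenvalues we attach a subgroup $G_\Sigma$, an operator analogue of Wielandt's residual with respect to a class of composition factors. Whether a subgroup contains $G_\Sigma$ can be decided by counting, one layer at a time. Consequently a commutator calculation in the associated Lie ring gives an exact inclusion of subgroups, rather than an inclusion modulo a later term of the lower central series. We use such inclusions to push a bounded term of the derived series into a subgroup that is nilpotent of bounded class.

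The Lie ring calculation behind Theorem B is Kreknin's \cite{kreknin}, and the dependence on the number of eigenvalues was observed for Lie rings by Shalev \cite{shalev}. That calculation orders the eigenvalues, and it can be transferred to the group when they lie in $\F_p$. Theorem A requires a different calculation, which treats each eigenvalue together with its inverse. The classification of finite simple groups enters only through \cite{rowley}, in the passage from nilpotent groups to arbitrary ones.

\section{Derived length of a $p$-group in the case of eigenvalues in $\F_p$}

We write $\gamma_i(G)$ and $G^{(i)}$ for the terms of the lower central and derived series, and we use the same notation in Lie algebras. Commutators are left-normed, so that $[x,y,z]=[[x,y],z]$. The following standard fact can be found in \cite[6.2.2]{go}.

\begin{lemma}\label{coprime}
Suppose that a group $A$ acts on a finite group $G$ and $(|A|,|G|)=1$. Then $C_{G/N}(A)=C_G(A)N/N$ for every $A$-invariant normal subgroup $N$ of $G$.
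\end{lemma}

In this section and the next we work under the following hypothesis.

\begin{hypothesis}\label{hyp}
Let $p$ be a prime and $n$ a positive integer not divisible by $p$. Assume that $G$ is a finite $p$-group with an automorphism $\varphi$ such that $\varphi^n=1$ and $C_G(\varphi)=1$.
\end{hypothesis}

The word ``invariant'' will mean ``$\varphi$-invariant''. By Lemma \ref{coprime} the hypothesis passes to all invariant sections of $G$.

Let $\omega$ be a primitive $n$th root of unity in an algebraic closure of the field $\Q_p$ of $p$-adic numbers, and put $R=\Z_p[\omega]$. This is a free $\Z_p$-module, of rank $\rho$ say, and $n$ is invertible in $R$. Regard $\varphi$ as a generator of a cyclic group of order $n$. The elements
$$e_a=\frac1n\sum_{i=0}^{n-1}\omega^{-ai}\varphi^i,\qquad a\in\Z/n\Z,$$
are orthogonal idempotents of $R\langle\varphi\rangle$ with sum $1$. Hence, if $V$ is an abelian invariant section of $G$, the module $V\otimes_{\Z_p}R$ is the direct sum of the submodules
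$$V_a=(V\otimes R)e_a=\{v\in V\otimes R\mid v\varphi=\omega^av\}.$$
The functor $V\mapsto V_a$ is exact, and $V_0=C_V(\varphi)\otimes R=0$.

Now let $H$ be any invariant section of $G$. Choose an invariant subnormal series of $H$ with abelian factors, and let $m_a(H)$ be the product of the orders $|V_a|$ over all factors $V$ of the series. By exactness and Schreier's refinement theorem for groups with operators, this number does not depend on the series. Clearly $m_0(H)=1$ and $\prod_am_a(H)=|H|^\rho$. Also $m_a(H)=m_a(N)m_a(H/N)$ for every invariant normal subgroup $N$ of $H$. We say that $a$ is a weight of $H$ if $m_a(H)>1$.

If $B$ is an invariant subgroup of $H$, put $B_0=B$ and $B_{i+1}=N_H(B_i)$. These subgroups are invariant. Since $H$ is a $p$-group, $B_r=H$ for some $r$, and
\begin{equation}\label{chain}
m_a(H)=m_a(B)\prod_{i=0}^{r-1}m_a(B_{i+1}/B_i).
\end{equation}
In particular $m_a(B)\leq m_a(H)$. Given $\Sigma\subseteq\Z/n\Z$, let us say that $B$ is $\Sigma$-full in $H$ if $m_a(B)=m_a(H)$ for all $a\in\Sigma$.

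\begin{lemma}\label{meet}
Let $H$ be an invariant subgroup of $G$, and let $B$ and $K$ be invariant subgroups of $H$. If $B$ is $\Sigma$-full in $H$, then $B\cap K$ is $\Sigma$-full in $K$.
\end{lemma}
\begin{proof}
Let $a\in\Sigma$. By \eqref{chain} we have $m_a(B_{i+1}/B_i)=1$ for every $i$. The subgroups $B_i\cap K$ form a subnormal series from $B\cap K$ to $K$. Its factor $(B_{i+1}\cap K)/(B_i\cap K)$ embeds in $B_{i+1}/B_i$, and the embedding commutes with $\varphi$. So $a$ is not a weight of any of these factors, and $m_a(B\cap K)=m_a(K)$.
\end{proof}

It follows that the intersection of two $\Sigma$-full subgroups of $H$ is again $\Sigma$-full in $H$. Thus $H$ has a unique smallest $\Sigma$-full subgroup, which we denote by $H_\Sigma$. An invariant subgroup of $H$ is $\Sigma$-full if and only if it contains $H_\Sigma$. We call the set $\Sigma$ stable if $p\Sigma=\Sigma$.

\begin{lemma}\label{basic}
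Let $H$ be an invariant subgroup of $G$ and $\Sigma\subseteq\Z/n\Z$.
\begin{enumerate}
\item If $\Pi\subseteq\Sigma$, then $H_\Pi\leq H_\Sigma$. Moreover $H_\emptyset=1$, and $H_\Sigma=H$ if $\Sigma$ contains all weights of $H$.
\item If $K$ is an invariant subgroup with $H_\Sigma\leq K\leq H$, then $K_\Sigma=H_\Sigma$.
\item If $\Sigma$ is stable, then all weights of $H_\Sigma/(H_\Sigma)'$ belong to $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the definition and the formula $\prod_am_a(H)=|H|^\rho$. In (2) we have $m_a(K)=m_a(H)$ for $a\in\Sigma$. So a subgroup of $K$ is $\Sigma$-full in $K$ exactly when it is $\Sigma$-full in $H$.

To prove (3), recall that the Galois group of $\Q_p(\omega)$ over $\Q_p$ is generated by the map $\omega\mapsto\omega^p$. As $\Sigma$ is stable, the idempotent $e=\sum_{a\in\Sigma}e_a$ has coefficients in $\Z_p$. Therefore it acts on $V=H_\Sigma/(H_\Sigma)'$, and $V=Ve\oplus V(1-e)$. The weights of the first summand lie in $\Sigma$ and those of the second lie outside $\Sigma$. The preimage of $Ve$ in $H_\Sigma$ is thus $\Sigma$-full in $H$. By the minimality of $H_\Sigma$ we have $V=Ve$.
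\end{proof}

For an invariant subgroup $H$ of $G$ we form the associated Lie algebra over $R$,
$$L=L(H)=\bigoplus_{i\geq1}\big(\gamma_i(H)/\gamma_{i+1}(H)\big)\otimes R.$$
It is generated by its first summand $(H/H')\otimes R$, and $\gamma_c(L)$ is the sum of the summands with $i\geq c$. The eigenspaces $L_a=Le_a$ form a $\Z/n\Z$-grading of $L$, that is, $L=\bigoplus_aL_a$ and $[L_a,L_b]\subseteq L_{a+b}$. We have $L_0=0$. Each invariant subgroup $B$ of $H$ determines the invariant subalgebra
$$L(H,B)=\bigoplus_{i\geq1}\big((B\cap\gamma_i(H))\gamma_{i+1}(H)/\gamma_{i+1}(H)\big)\otimes R.$$
Computing $m_a(B)$ from the series $B\cap\gamma_i(H)$, we find that
\begin{equation}\label{count}
m_a(B)=|L(H,B)\cap L_a|.
\end{equation}

The next lemma is the tool that carries information from the Lie algebra back to the group.

\begin{lemma}\label{transfer}
Let $B\leq H$ be invariant subgroups of $G$. Put $L=L(H)$, and let $\Sigma\subseteq\Z/n\Z$ and $c\geq1$.
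\begin{enumerate}
\item If $H_\Sigma\leq B$, then $L_a\subseteq L(H,B)$ for all $a\in\Sigma$.
\item If $\gamma_c(L)\cap L_a\subseteq L(H,B)$ for all $a\in\Sigma$, then $(\gamma_c(H))_\Sigma\leq B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate from \eqref{count}. For (2), put $K=\gamma_c(H)$. Then $L(H,K)=\gamma_c(L)$ and $L(H,B\cap K)=L(H,B)\cap\gamma_c(L)$. So for $a\in\Sigma$ the equality \eqref{count} gives
$$m_a(B\cap K)=|\gamma_c(L)\cap L_a|=m_a(K).$$
Hence $B\cap K$ is $\Sigma$-full in $K$, and so it contains $K_\Sigma$.
\end{proof}

\begin{proposition}\label{split}
Assume Hypothesis \ref{hyp}. Suppose that $G$ has exactly $d$ weights and that $pa=a$ for each weight $a$. Then the derived length of $G$ is at most $2^d-1$.
\end{proposition}
\begin{proof}
Represent the weights of $G$ by integers $0<s_1<\dots<s_d<n$. For $0\leq k\leq d$ put $\Sigma_k=\{s_{k+1},\dots,s_d\}$. All these sets are stable. We prove by induction on $k$ that
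\begin{equation}\label{claim}
H^{(2^k-1)}\leq H_{\Sigma_k}\quad\text{for every invariant subgroup $H$ of $G$.}
\end{equation}
Since $\Sigma_d$ is empty, the case $k=d$ is the proposition. The case $k=0$ holds by Lemma \ref{basic}(1).

Suppose that \eqref{claim} holds for some $k<d$. Write $f=2^k-1$, $s=s_{k+1}$, $\Sigma=\Sigma_k$ and $\Pi=\Sigma_{k+1}$. Fix an invariant subgroup $H$ and put
$$J=H_\Sigma,\qquad B=H_\Pi,\qquad L=L(J),\qquad M=L(J,B).$$
Here $B\leq J$ and $B=J_\Pi$ by Lemma \ref{basic}. Hence Lemma \ref{transfer}(1) shows that $L_b\subseteq M$ for all $b\in\Pi$.

By Lemma \ref{basic}(3) the algebra $L$ is generated by the components $L_b$ with $b\in\Sigma$. Therefore $\gamma_2(L)\cap L_s$ is spanned by commutators $[u,y]$, where $y\in L_b$ for some $b\in\Sigma$ and $u\in L_{s-b}$. If $b=s$, then $u\in L_0=0$. If $b>s$, then $y\in M$, and $u\in L_a$ for the integer $a=n+s-b$, which satisfies $s<a<n$. Either $a$ is not a weight of $G$ and $u=0$, or $a\in\Pi$ and $u\in M$. In all cases $[u,y]\in M$.

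We have shown that $\gamma_2(L)\cap L_a\subseteq M$ for every $a\in\Sigma$. By Lemma \ref{transfer}(2) it follows that $(J')_\Sigma\leq B$. Applying the induction hypothesis first to $H$ and then to $J'$, we obtain
$$H^{(2f+1)}\leq(J')^{(f)}\leq(J')_\Sigma\leq B.$$
As $2f+1=2^{k+1}-1$, this completes the induction.
\end{proof}

\section{Derived length of a $p$-group in the case of order six}

When $n=6$ and $p\equiv5\pmod 6$, a stable set contains $-a$ together with $a$. The weights can then no longer be removed one at a time. On the other hand, components with opposite indices commute, and we begin with a consequence of this.

\begin{lemma}\label{opposite}
Assume Hypothesis \ref{hyp}. Let $H$ be an invariant subgroup of $G$ such that all weights of $H/H'$ belong to $\{a,-a\}$. If $a$ has additive order $k$, then $\gamma_k(H)=1$.
\end{lemma}
\begin{proof}
The algebra $L=L(H)$ is generated by $L_a\cup L_{-a}$, and $[L_a,L_{-a}]=0$. Consider a commutator $[y_1,\dots,y_k]$ in these generators. If all entries lie in the same component, the commutator belongs to $L_0=0$. Otherwise let $y_j$ be the first entry that is not in the component of $y_1$. It commutes with each of $y_1,\dots,y_{j-1}$, so the commutator is again zero. Thus $\gamma_k(L)=0$, whence $\gamma_k(H)=1$.
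\end{proof}

The following calculation takes the place of Kreknin's argument.

\begin{lemma}\label{lie}
Let $L$ be a $\Z/6\Z$-graded Lie algebra over a commutative ring, with $L_0=0$. Suppose that $L$ is generated by $L_1\cup L_5\cup Y_2\cup Y_4$, where $Y_2\subseteq L_2$ and $Y_4\subseteq L_4$. Let $M$ be a subalgebra containing $L_1$, $L_5$, $[L_2,Y_2]$ and $[L_4,Y_4]$. Then $M$ contains $\gamma_7(L)\cap L_2$ and $\gamma_7(L)\cap L_4$.
\end{lemma}
\begin{proof}
We use the Jacobi identity in the form $[a,b,c]=[a,c,b]+[a,[b,c]]$, together with the relations $[L_1,L_5]=[L_2,L_4]=0$. They give
\begin{equation}\label{125}
[L_1,L_2,L_5]\subseteq[L_1,[L_2,L_5]]\subseteq[L_1,L_1]\subseteq M.
\end{equation}
We claim that for every $l\geq1$
\begin{equation}\label{step}
\gamma_{l+3}(L)\cap L_2\subseteq M+[\gamma_l(L)\cap L_4,L_5,L_5].
\end{equation}
The left-hand side is spanned by elements $v=[r,z,y,x]\in L_2$, where $x,y,z$ are among the given generators and $r\in\gamma_l(L)$ is homogeneous. Put $t=[r,z]$. We may assume that $v\neq0$.

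If $x\in L_1$, then $v\in[L_1,L_1]\subseteq M$. If $x\in Y_4$, then $v\in[L_4,Y_4]\subseteq M$. The case $x\in Y_2$ would give $[t,y]\in L_0$. So let $x\in L_5$, which means that $[t,y]\in L_3$.

If $y\in L_1$ or $y\in Y_2$, then $[t,y]\in[L_1,L_2]$, and $v\in M$ by \eqref{125}. If $y\in L_5$, then $t\in\gamma_l(L)\cap L_4$, and $v$ lies in the last term of \eqref{step}. So let $y\in Y_4$, which means that $t\in L_5$.

The case $z\in L_5$ would give $r\in L_0$. If $z\in Y_2$, then $r\in L_3$ and $[r,z,y]=[r,y,z]\in[L_1,L_2]$, so that $v\in M$ by \eqref{125}. There remain the cases $z\in Y_4$ and $z\in L_1$. Put $w=[y,x]\in L_3$. Then
$$v=[t,x,y]+[t,w]=[t,x,y]+[r,w,z]+[r,[z,w]],$$
and $[t,x,y]\in[L_4,Y_4]\subseteq M$.

If $z\in Y_4$, then $r\in L_1$. Hence $[r,w,z]\in[L_4,Y_4]$ and $[r,[z,w]]\in[L_1,L_1]$, so $v\in M$.

If $z\in L_1$, then $r\in L_4$, and $[r,w,z]\in[L_1,L_1]\subseteq M$. Since $[z,x]=0$, we have $[z,w]=[z',x]$, where $z'=[z,y]\in L_5$. Therefore
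$$[r,[z,w]]=[r,z',x]-[r,x,z']\in[\gamma_l(L)\cap L_4,L_5,L_5].$$
This proves \eqref{step}.

The hypotheses are unchanged when every index is replaced by its negative. So \eqref{step} with $l=1$ also yields
$$\gamma_4(L)\cap L_4\subseteq M+[L_2,L_1,L_1].$$
Substituting this in \eqref{step} with $l=4$, and recalling that $L_5\subseteq M$, we get
$$\gamma_7(L)\cap L_2\subseteq M+[L_2,L_1,L_1,L_5,L_5].$$
As $L_1$ commutes with $L_5$, the last term equals $[L_2,L_5,L_5,L_1,L_1]$. This is zero because $[L_2,L_5,L_5]\subseteq L_0$. Thus $\gamma_7(L)\cap L_2\subseteq M$, and the other inclusion follows by symmetry.
\end{proof}

For the rest of the section we assume Hypothesis \ref{hyp} with $n=6$, and we put
$$\Pi=\{1,5\},\qquad\Sigma=\{1,2,4,5\},\qquad C=C_G(\varphi^3).$$
Since $p\equiv\pm1\pmod6$, the set $\Pi$ is stable. For an abelian invariant section $V$ we have $C_V(\varphi^3)\otimes R=V_2+V_4$. So Lemma \ref{coprime} shows that, for every invariant subgroup $H$ with Lie algebra $L=L(H)$,
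\begin{equation}\label{even}
L(H,H\cap C)=L_2+L_4.
\end{equation}
In particular, the weights of $C$ belong to $\{2,4\}$, and $C$ is $\{2,4\}$-full in $G$. Lemmas \ref{opposite} and \ref{basic}(3) now give
\begin{equation}\label{class}
\gamma_3(C)=1\qquad\text{and}\qquad\gamma_6(G_\Pi)=1.
\end{equation}
Our aim is to show that a bounded term of the derived series of $G$ lies in $G_\Pi$.

\begin{lemma}\label{three}
If $H$ is an invariant subgroup of $G$, then $H'\leq H_\Sigma$.
\end{lemma}
\begin{proof}
Let $L=L(H)$. By Lemma \ref{transfer}(1) the subalgebra $L(H,H_\Sigma)$ contains $L_1,L_2,L_4$ and $L_5$. Hence it also contains $\gamma_2(L)\cap L_3=[L_1,L_2]+[L_4,L_5]$. Now apply Lemma \ref{transfer}(2) with $c=2$ to the set $\{1,2,3,4,5\}$, which contains all weights of $H'$.
\end{proof}

\begin{lemma}\label{descent}
Let $Y$ be an invariant subgroup of $C$ and put $H=\langle G_\Pi,Y\rangle$. Let $B$ be an invariant subgroup of $H$ containing $G_\Pi$ and $[H\cap C,Y]$. Then $H^{(4)}\leq B$.
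\end{lemma}
\begin{proof}
Put $L=L(H)$ and $M=L(H,B)$. The group $H/H'$ is the product of the images of $G_\Pi$ and $Y$. The weights of the first image lie in $\Pi$ by Lemma \ref{basic}(3), and those of the second lie in $\{2,4\}$. Write $(YH'/H')\otimes R=Y_2+Y_4$ with $Y_a\subseteq L_a$. Then $L$ is generated by $L_1\cup L_5\cup Y_2\cup Y_4$.

By Lemma \ref{basic}(2) we have $H_\Pi=G_\Pi\leq B$, so $M$ contains $L_1$ and $L_5$. By \eqref{even}, the submodule $[L_2+L_4,Y_2+Y_4]$ is spanned by the images in $\gamma_{i+1}(H)/\gamma_{i+2}(H)$ of the commutators $[x,y]$, where $i\geq1$, $x\in C\cap\gamma_i(H)$ and $y\in Y$. These commutators belong to $B$. Hence $M$ contains $[L_2,Y_2]$ and $[L_4,Y_4]$.

Lemma \ref{lie} now shows that $\gamma_7(L)\cap L_a\subseteq M$ for every $a\in\Sigma$. Put $K=\gamma_7(H)$. Then $K_\Sigma\leq B$ by Lemma \ref{transfer}(2). Since $H^{(3)}\leq\gamma_8(H)\leq K$, Lemma \ref{three} gives $H^{(4)}\leq K'\leq K_\Sigma\leq B$.
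\end{proof}

\begin{proposition}\label{six}
Under Hypothesis \ref{hyp} with $n=6$ the derived length of $G$ is at most $12$.
\end{proposition}
\begin{proof}
Put $H_1=\langle G_\Pi,C\rangle$ and $H_2=\langle G_\Pi,C'\rangle$. The subgroup $H_1$ is $\Sigma$-full in $G$, because $G_\Pi$ is $\{1,5\}$-full and $C$ is $\{2,4\}$-full. So $G'\leq H_1$ by Lemma \ref{three}.

Lemma \ref{descent} with $Y=C$ and $B=H_2$ shows that $H_1^{(4)}\leq H_2$. By \eqref{class} we have $[C,C']=1$. Hence the same lemma applies with $Y=C'$ and $B=G_\Pi$, and it shows that $H_2^{(4)}\leq G_\Pi$. Altogether $G^{(9)}\leq G_\Pi$. Finally $(G_\Pi)^{(3)}\leq\gamma_8(G_\Pi)=1$ by \eqref{class}, so $G^{(12)}=1$.
\end{proof}

\section{Proofs of Theorems A and B}

The reduction to $p$-groups rests on two published results. Rowley proved that a finite group with a fixed-point-free automorphism is soluble \cite{rowley}. Dade proved that if a finite soluble group has a Carter subgroup (a self-normalizing nilpotent subgroup) of composition length $l$, then its Fitting height is at most $10(2^l-1)-4l$ \cite{dade}.

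\begin{lemma}\label{reduction}
Let $G$ be a finite group with a fixed-point-free automorphism $\varphi$ of order dividing $n$. Let $l$ be the number of prime factors of $n$, counted with multiplicity. Then $G$ has a characteristic series of length at most $10(2^l-1)-4l$ with nilpotent factors, and $\varphi$ is fixed-point-free on each factor.
\end{lemma}
\begin{proof}
The group $G$ is soluble by Rowley's theorem. Let a cyclic group $A$ of order $n$ act on $G$, with a generator acting as $\varphi$. In the semidirect product $GA$ we have $N_G(A)=C_G(A)=1$, so $A$ is a Carter subgroup. Dade's theorem now bounds the length of the Fitting series of $G$. A fixed-point-free automorphism of a finite group remains fixed-point-free on every invariant section \cite[10.1.3]{go}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\varphi$ be the given automorphism, and suppose first that $G$ is a $p$-group. If $p\geq5$, then $G^{(12)}=1$ by Proposition \ref{six}. Let $p\in\{2,3\}$. The automorphism $\varphi$ acts on $C_G(\varphi^p)$ with order dividing $p$. It would therefore have a nontrivial fixed point if this subgroup were nontrivial. So $\varphi^p$ is fixed-point-free, and it satisfies Hypothesis \ref{hyp} with $n=6/p$. All weights then belong to $\{1,-1\}$, and Lemma \ref{opposite} gives $\gamma_3(G)=1$.

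A finite nilpotent group is the direct product of its Sylow subgroups, which are characteristic. Hence the derived length of $G$ is at most $12$ whenever $G$ is nilpotent. In general we apply Lemma \ref{reduction} with $l=2$. It gives a series with at most $22$ factors, each of derived length at most $12$. So the derived length of $G$ is at most $264$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Since $n$ divides $p-1$, Hypothesis \ref{hyp} holds and $pa=a$ for all $a\in\Z/n\Z$. Moreover $\omega\in\Z_p$, and its residue modulo $p$ has order $n$. The weights of $G$ are therefore in bijection with the eigenvalues of $\varphi$ on the $\varphi$-composition factors of $G$. Since $0$ is not a weight, $d\leq n-1$. The theorem now follows from Proposition \ref{split}.
\end{proof}

We close with three consequences.

\begin{corollary}
Let $\varphi$ be an automorphism of order $n$ of a group $G$.
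\begin{enumerate}
\item If $G$ is locally finite, $n=6$ and $C_G(\varphi)=1$, then $G$ is soluble of derived length at most $264$.
\item If $G$ is finite, $C_G(\varphi)=1$ and all prime divisors of $|G|$ are congruent to $1$ modulo $n$, then the derived length of $G$ is bounded in terms of $n$ only.
\item If $G$ is a finite $p$-group, $n$ divides $p-1$ and $|C_G(\varphi)|=p^m$, then the derived length of $G$ is less than $(m+1)2^{n-1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) every finite subset of $G$ lies in a finite invariant subgroup, to which Theorem A applies. Part (2) follows from Lemma \ref{reduction} and Theorem B.

For (3), put $q=2^{n-1}$ and consider the sections $G^{(jq)}/G^{(jq+q)}$ with $0\leq j\leq m$. By Lemma \ref{coprime}, the product of the orders of their fixed-point subgroups is at most $p^m$. Hence $\varphi$ is fixed-point-free on at least one of these $m+1$ sections. For the corresponding $j$, Theorem B gives $G^{(jq+q-1)}=G^{(jq+q)}$. Since $G$ is soluble, $G^{(jq+q-1)}=1$.
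\end{proof}

\begin{thebibliography}{99}

\bibitem{dade} E. C. Dade, Carter subgroups and Fitting heights of finite solvable groups, Illinois J. Math. {\bf 13} (1969), 449--514.

\bibitem{go} D. Gorenstein, Finite Groups, Chelsea, New York, 1980.

\bibitem{gorher} D. Gorenstein and I. N. Herstein, Finite groups admitting a fixed-point-free automorphism of order 4, Amer. J. Math. {\bf 83} (1961), 71--78.

\bibitem{higman} G. Higman, Groups and rings having automorphisms without non-trivial fixed elements, J. London Math. Soc. {\bf 32} (1957), 321--334.

\bibitem{khbook} E. I. Khukhro, Nilpotent Groups and their Automorphisms, de Gruyter, Berlin, 1993.

\bibitem{khsurvey} E. I. Khukhro, Problems of bounding the $p$-length and Fitting height of finite soluble groups, J. Sib. Fed. Univ. Math. Phys. {\bf 6} (2013), 462--478.

\bibitem{kovacs} L. G. Kov\'acs, Groups with regular automorphisms of order four, Math. Z. {\bf 75} (1961), 277--294.

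\bibitem{kreknin} V. A. Kreknin, The solubility of Lie algebras with regular automorphisms of finite period, Dokl. Akad. Nauk SSSR {\bf 150} (1963), 467--469.

\bibitem{rowley} P. Rowley, Finite groups admitting a fixed-point-free automorphism group, J. Algebra {\bf 174} (1995), 724--727.

\bibitem{shalev} A. Shalev, Automorphisms of finite groups of bounded rank, Israel J. Math. {\bf 82} (1993), 395--404.

\bibitem{shum} P. Shumyatsky, On the exponent of a verbal subgroup in a finite group, J. Aust. Math. Soc. {\bf 93} (2012), 325--332.

\bibitem{thompson} J. G. Thompson, Finite groups with fixed-point-free automorphisms of prime order, Proc. Nat. Acad. Sci. U.S.A. {\bf 45} (1959), 578--581.

\end{thebibliography}

\end{document}
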